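\documentclass[11pt, reqno]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}
\title{Conical singularities that fatten in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For each $n\geq 3$ and each large integer $N$ we construct an embedded self-shrinker $\Sigma_N\subset\R^{n+1}$ with entropy below $2$ and two asymptotically conical ends. It consists of two nearly flat sheets joined along $2N$ thin necks, whose positions are found variationally. We deduce that in every dimension some smooth closed hypersurface develops an isolated conical singularity under mean curvature flow and then fattens. Such counterexamples to the non-fattening conjecture of Evans-Spruck were previously known for $2\leq n\leq 6$.
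\end{abstract}

\section{Introduction}

A hypersurface $\Sigma\subset\R^{n+1}$ with mean curvature vector $\mathbf{H}$ and position vector $X$ is a \emph{self-shrinker} when
\begin{equation}
\mathbf{H}+\tfrac12X^\perp=0.
\end{equation}
Equivalently, $\{\sqrt{-t}\,\Sigma\}_{t<0}$ is a mean curvature flow (MCF). Huisken's monotonicity formula \cite{Hu} makes these flows the models for singularities. Self-shrinkers are also the critical points of the Gaussian area
\begin{equation}
F(\Sigma)=(4\pi)^{-n/2}\int_\Sigma e^{-|X|^2/4}.
\end{equation}
The \emph{entropy} $\lambda(\Sigma)$ of Colding-Minicozzi is the supremum of $F$ over all translates and dilates of $\Sigma$. For a self-shrinker of polynomial volume growth it equals $F(\Sigma)$ (Lemma 7.10 in \cite{CM}).

We call $\Sigma$ \emph{asymptotically conical} if, as $t\to0^-$, the hypersurfaces $\sqrt{-t}\,\Sigma$ converge smoothly away from the origin to a cone with smooth embedded link. In $\R^3$ many examples are available (see \cite{KKM}, \cite{SZ}). Those closest to ours were predicted by Angenent-Chopp-Ilmanen \cite{ACI} and constructed by Ilmanen-White \cite{IW} and Ketover \cite{Ket}. They resemble two copies of a plane joined by a ring of necks, and Ketover's have entropy less than $2$. Both constructions rely on the genus of a surface to control the limit.

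Write points of $\R^{n+1}$ as $(x,z)\in\R^n\times\R$, and let $\Pi=\{z=0\}$. We prove:

\begin{thm}[Self-shrinking doubled hyperplane]\label{main}
Let $n\geq 3$. There are constants $c,C>0$ such that for every sufficiently large integer $N$ there is a smooth, connected, properly embedded self-shrinker $\Sigma_N\subset\R^{n+1}$ with these properties:
\begin{enumerate}[(a)]
\item $e^{-CN}\leq 2-\lambda(\Sigma_N)\leq e^{-cN}$.
\item $\Sigma_N$ is invariant under the reflections in $x_1$ and in $z$, and under $O(n-1)$ acting on $(x_2,\dots,x_n)$.
\item $\Sigma_N$ is diffeomorphic to the double of the complement in $\R^n$ of disjoint tubular neighborhoods of $2N$ round $(n-2)$-spheres.
\item $\Sigma_N$ converges as a varifold to $2\Pi$ when $N\to\infty$.
\item $\Sigma_N$ is asymptotically conical with two graphical ends. Its cone is $\{|z|=u_\infty(x)\}$, where $0<u_\infty(x)\leq e^{-cN}|x|$ for $x\neq0$.
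\end{enumerate}
\end{thm}

\subsection{Fattening in higher dimensions}
The level set flow (\cite{CGG}, \cite{ES}) continues MCF past its singularities. It \emph{fattens} if one of its time slices has interior, in which case the evolution is not unique. Evans-Spruck \cite{ES} conjectured that smooth initial hypersurfaces never fatten.

For $n=2$ this was disproved by Ilmanen-White \cite{IW}, and also by Ketover \cite{Ket} in combination with \cite{LZ} and \cite{CDS}. For $3\leq n\leq 6$, Lee-Zhao \cite{LZ} obtained closed counterexamples from self-shrinkers found by Angenent-Ilmanen-Vel\'azquez \cite{AIV}. Two ingredients of that argument are restricted to $n\leq6$. The self-shrinkers of \cite{AIV} owe their existence to the instability of the quadratic minimal cones, and these cones are stable for $n\geq7$. Moreover, the theorem of Chodosh, Daniels-Holgate and Schulze \cite{CDS}, which transfers fattening from a cone to a closed flow, needs the outermost self-expanders to be smooth. Products of lower dimensional self-shrinkers with $\R^k$ also occur as singularity models of closed flows, by Chen-Lee-Sun-Zhao \cite{CLSZ}, but they are not asymptotically conical. As far as we know, no isolated conical singularity arising from smooth data had been shown to fatten when $n\geq7$.

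\begin{thm}[Fattening in every dimension]\label{main2}
Let $n\geq3$ and let $N$ be sufficiently large. There is a smooth MCF $\{M_t\}_{-1\leq t<0}$ of closed embedded hypersurfaces in $\R^{n+1}$ with an isolated conical singularity at time $0$ modeled on $\Sigma_N$, such that the level set flow of $M_{-1}$ has non-empty interior at all small positive times. The level set flow of $\Sigma_N$ fattens as well.
\end{thm}

Together with the case $n=2$, this answers the question of Evans-Spruck in all dimensions $n\geq 2$. Our proof does not use \cite{AIV} or \cite{CDS}.

\subsection{Sketch}
After dividing by $O(n-1)$, the hyperplane $\Pi$ becomes a weighted half-plane, and we look for two sheets over it joined by small catenoids. Following Kapouleas' linearized doubling method (\cite{Kap}, \cite{KM}; see \cite{KZ} for doublings in dimension four), the upper sheet is modeled on a Jacobi field of $\Pi$ with logarithmic poles. The symmetry group cannot permute many necks, so their positions and sizes are all independent unknowns.

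We select them by maximizing an interaction energy. This energy was introduced by Chu-Stern \cite{CSt} to double index one minimal surfaces in generic closed three-manifolds. The estimates of Section \ref{necks} are counterparts of theirs, and the use of the second eigenvalue in Lemma \ref{positive} is also taken from \cite{CSt}. Two new difficulties appear here. The half-plane is not compact and its weight vanishes on the boundary, so we must keep the necks from escaping. In addition, Chu-Stern perturb the metric to make the maximum non-degenerate, which we cannot do. Instead we solve the self-shrinker equation modulo translations of the necks, and maximize the Gaussian area of the resulting hypersurfaces. This is a variational Lyapunov-Schmidt reduction (cf.\ \cite{AM}). The necks have size exponentially small in $N$, so any estimate may lose a power of $N$, and this keeps the analysis short.

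The reason for fattening is the one found in \cite{ACI}. At the singular time the two sheets touch at a point and are almost flat. They may then separate, or a hole may open at the point of contact. We realize both options by explicit barriers, which require no regularity theory.

Section \ref{setting} fixes the setting, and Section \ref{necks} places the necks. Sections \ref{approx} and \ref{linear} contain the approximate solutions and the linear theory. We construct $\Sigma_N$ in Section \ref{existence} and complete the proof of Theorem \ref{main} in Section \ref{ends}. Theorem \ref{main2} is proved in Section \ref{fattening}. Section \ref{appendix} is an appendix on the stability operator of $\Pi$.

\section{The invariant setting}\label{setting}

A function on $\R^n$ is \emph{invariant} if it is even in $x_1$ and depends only on $x_1$ and $r=|(x_2,\dots,x_n)|$. All functions on $\R^n$ below are invariant. We regard them also as even functions on the half-plane $P=\{(x_1,r): r>0\}$. Let $\bar x$ be the mirror image of $x\in P$, and let $P_+=P\cap\{x_1>0\}$. The probability measure $d\gamma=(4\pi)^{-n/2}e^{-|x|^2/4}dx$ becomes $w\,dx$ on $P$, where
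\[
w=c_n r^{n-2}e^{-|x|^2/4}.
\]
The stability operator of $\Pi$ and its quadratic form are
\[
L=\Delta_{\R^n}-\tfrac12x\cdot\nabla+\tfrac12=w^{-1}\operatorname{div}_P(w\nabla\,\cdot\,)+\tfrac12,\qquad
Q(\phi)=\int\big(|\nabla\phi|^2-\tfrac12\phi^2\big)d\gamma.
\]
Invariant eigenfunctions of $L$ are Hermite polynomials of even degree, with eigenvalues $\frac12,-\frac12,-\frac32,\dots$. Thus $L$ is invertible, $L^{-1}1=2$, and
\begin{equation}\label{indexone}
Q(\phi)>0\quad\text{if }\phi\neq0\text{ and }\int\phi\,d\gamma=0.
\end{equation}
Integration by parts gives $\int|x|^2\phi^2d\gamma\leq\int(16|\nabla\phi|^2+4n\phi^2)d\gamma$. So for $R$ large, $Q$ is positive on functions vanishing in $B_R$, and $L$ obeys the maximum principle on $\{|x|>R\}$ for functions in $H^1(\gamma)$.

Let $G(x,y)$ be the kernel of $L^{-1}$ with respect to $\gamma$. It is symmetric, and even in each variable. Set
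\[
B(x,y)=4\pi\sqrt{w(x)w(y)}\,G(x,y).
\]
The next two propositions are proved in Section \ref{appendix}.

\begin{prop}[Green's function]\label{green}
We have:
\begin{enumerate}
\item $B(x,y)\leq Cw(x)^{1/12}w(y)^{1/12}$.
\item $\int_PB(x,y)\sqrt{w(x)}\,dx=8\pi\sqrt{w(y)}$.
\item $B(x,y)=\log|x-y|+\log|x-\bar y|+E(x,y)$, where $E$ is locally Lipschitz on $P\times P$ and $x\mapsto E(x,x)$ is smooth. For $x$ in a bounded set and $y$ in a compact subset of $P$, we have $|G(x,y)|\leq C(1+|\log|x-y||+|\log|x-\bar y||)$.
\item If $\mu$ is bounded with compact support in $P$ and $\int\mu\sqrt w\,dx=0$, then $\iint B(x,y)\mu(x)\mu(y)\,dx\,dy\leq0$.
\end{enumerate}
\end{prop}

Let $|f|_{k,\ell}$ denote the $C^{k,1/2}$ norm of $x\mapsto f(\ell x)$ on $\{1\leq|x|\leq2\}$.

\begin{prop}[Estimate at infinity]\label{infinity}
Fix $R$ large. Suppose $\psi$ lies in $H^1(\gamma)$ on $\{|x|>R\}$, that $|\psi|\leq1$ on $\{|x|=R\}$, and that $|L\psi|_{0,\ell}\leq \ell^{-1}$ for all $\ell\geq R$. Then $|\psi|_{2,\ell}\leq C\ell$ for all $\ell\geq2R$.
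\end{prop}

\section{Placing the necks}\label{necks}

For small $\varepsilon>0$ consider the compact set $K=\{x\in P: x_1\geq0,\ w(x)\geq\varepsilon\}$. Given $p=(p_1,\dots,p_N)\in K^N$, write $w_i=w(p_i)$ and define a symmetric matrix $\mathbf B=(B_{ij})$ by
\[
B_{ij}=B(p_i,p_j)\ \ (i\neq j),\qquad B_{ii}=\log|p_i-\bar p_i|+E(p_i,p_i)-\log(2\sqrt{w_i}).
\]
For $a\in[0,\infty)^N$ set
\begin{equation}
\Phi(a,p)=\sum_{i,j}B_{ij}a_ia_j+\sum_ia_i^2\log a_i,
\end{equation}
with the convention $0\cdot(-\infty)=0$. This function is upper semicontinuous, so it has a maximum $m_N$ subject to $|a|=1$ and $p\in K^N$. If $\Phi$ is finite and all $a_i$ are positive, then $a$ is critical for $\Phi(\cdot,p)$ on the unit sphere exactly when
\begin{equation}\label{EL}
(\mathbf Ba)_i+a_i\log a_i=\Phi(a,p)\,a_i\quad\text{for all } i.
\end{equation}
Let $\cM$ be the set of pairs $(a,p)$ with $|a|=1$, all $a_i>0$ and $p\in K^N$ which satisfy \eqref{EL} and $\Phi(a,p)\geq m_N-1/N$.

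\begin{prop}[Almost maximizers]\label{config}
There are $\varepsilon,c,C>0$ such that the following holds for large $N$. We have $cN\leq m_N\leq CN$. The set $\cM$ is compact and contains all maximizers of $\Phi$. Each $(a,p)\in\cM$ satisfies
\[
c\leq\sqrt N\,a_i\leq C,\qquad w_i\geq2\varepsilon,\qquad |p_i-p_j|\geq\frac cN\ \ (i\neq j),\qquad |p_i-\bar p_i|\geq\frac cN.
\]
\end{prop}

\begin{proof}
Until $\varepsilon$ is fixed in Step 3, named constants are independent of $\varepsilon$, while terms written $O(\cdot)$ or $o(\cdot)$ may depend on it.

\medskip\noindent\emph{Step 1: The maximum.}
By Proposition \ref{green}(1) and $\sum a_j\leq\sqrt N$,
\begin{equation}\label{upper}
\Phi(a,p)\leq C\Big(\sum_ja_jw_j^{1/12}\Big)^2+O(1)\leq C_1N.
\end{equation}
Since $\langle L^{-1}1,1\rangle>0$, approximating a multiple of $\sqrt w$ in $L^2(P_+)$ gives a smooth probability density $\mu$ with compact support in $P_+$ and $\iint B\mu\mu>0$. Take $\varepsilon$ so small that $K$ contains its support. If $a_i=N^{-1/2}$ and the $p_i$ are independent with law $\mu$, the expectation of $\Phi$ is $(N-1)\iint B\mu\mu+O(\log N)$. Hence $m_N\geq cN$.

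\medskip\noindent\emph{Step 2: No neck is small.}
Suppose only that $|a|=1$ and $\Phi(a,p)\geq m_N-1/N$. By \eqref{upper} and H\"older's inequality, $\sum a_j\sqrt{w_j}\geq c\sqrt N$. Fix $i$ and put $S_i(x)=\sum_{j\neq i}a_jB(x,p_j)$. Proposition \ref{green} gives
\begin{equation}\label{Si}
S_i\leq C\sqrt N\,w^{1/12},\qquad\int_PS_i\sqrt w\,dx\geq c\sqrt N.
\end{equation}
As $\sqrt w$ is integrable, there is a point $q$ in a fixed compact subset of $P_+$ with $S_i(q)\geq c_1\sqrt N$. We take $\varepsilon$ so small that $K$ contains this subset.

Assume $a_i\leq\kappa/\sqrt N$ with $\kappa\leq1$, and let $\Phi'$ be the value of $\Phi$ after $a_i$ is replaced by $0$. By \eqref{Si},
\begin{equation}\label{loss}
\Phi(a,p)\leq\Phi'+C\kappa+o(1).
\end{equation}
In particular $0\leq\Phi'\leq C_1N$. Now move $p_i$ to $q$ and give it the weight $\beta/\sqrt N$, where $\beta=c_1/C_1$. Rescale the other weights so that the total norm is $1$. The square of the rescaling factor is $1+O(1/N)$ and is at least $1-\beta^2/N$. The new value of $\Phi$ is therefore at least
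\[
\Phi'-C_1\beta^2+2c_1\beta-o(1)=\Phi'+c_1^2/C_1-o(1).
\]
For a small fixed $\kappa$, this and \eqref{loss} contradict $\Phi(a,p)\geq m_N-1/N$. Thus $a_i\geq c/\sqrt N$ for all $i$. In particular every maximizer lies in $\cM$.

\medskip\noindent\emph{Step 3: No neck escapes.}
Let $(a,p)\in\cM$. By \eqref{EL} and \eqref{Si},
\[
cNa_i\leq S_i(p_i)+O(a_i)\leq C\sqrt N\,w_i^{1/12}+O(a_i).
\]
So $a_i\leq Cw_i^{1/12}/\sqrt N$. By Step 2, $w_i\geq c_2$ with $c_2$ independent of $\varepsilon$. We now fix $\varepsilon\leq c_2/2$.

\medskip\noindent\emph{Step 4: The necks are separated.}
Keep $a$ and the other points fixed, and average $\Phi$ as $p_i$ runs over the circle of radius $1/N$ about its original position. A point that crosses $\{x_1=0\}$ is replaced by its mirror image. By Step 3 these configurations are admissible, so the average exceeds $\Phi(a,p)$ by at most $1/N$.

The terms involving $E$ and $w_i$ change by $O(1/N)$, because $a_i\sum a_j\leq C$. The average of $\log|x-q|$ exceeds its central value by $\log^+(1/(N|p_i-q|))\geq0$. The average of $\log|x-\bar x|$ exceeds its central value by at least $\log^+(1/(N|p_i-\bar p_i|))-C$. Hence for each $j\neq i$,
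\[
2a_ia_j\log^+\frac1{N|p_i-p_j|}+a_i^2\log^+\frac1{N|p_i-\bar p_i|}\leq\frac CN.
\]
Step 2 now gives the separation. These bounds imply that $\cM$ is compact.
\end{proof}

For $(a,p)\in\cM$ put $\sigma=e^{-\Phi(a,p)}a$. Then \eqref{EL} becomes
\begin{equation}\label{match}
(\mathbf B\sigma)_i+\sigma_i\log\sigma_i=0.
\end{equation}
Conversely, a positive solution of \eqref{match} gives a solution $a=\sigma/|\sigma|$ of \eqref{EL} with $\Phi=-\log|\sigma|$. The linearization of \eqref{match} in $\sigma$ is
\[
T=\mathbf B+\operatorname{diag}(1+\log\sigma_i).
\]

\begin{lemma}\label{T}
For $(a,p)\in\cM$ and $N$ large, $T$ is invertible and $|T^{-1}|\leq1$.
\end{lemma}

\begin{proof}
Let $\mu_i$ be the uniform probability density on the disk of radius $c/(3N)$ about $p_i$. By Proposition \ref{green}(3) and the mean value property, $\iint B\mu_i\mu_j$ equals $B_{ij}+O(1/N)$ if $i\neq j$, and $B_{ii}+O(\log N)$ if $i=j$. Proposition \ref{green}(4) then gives $b\cdot\mathbf Bb\leq C(\log N)|b|^2$ on the hyperplane $\sum b_i\int\mu_i\sqrt w=0$. Since $\log\sigma_i\leq-cN$, the matrix $T$ has at most one eigenvalue greater than $-1$. That eigenvalue is $1$, since $T\sigma=\sigma$ by \eqref{match}.
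\end{proof}

\section{Approximate self-shrinkers}\label{approx}

Fix $(a,p)\in\cM$ and set
\[
\tau=N^{-1/2}e^{-m_N},\qquad\tau_i=\sigma_i/\sqrt{w_i},\qquad\delta=\tau^{2/3}.
\]
Then $c\tau\leq\tau_i\leq C\tau$ and $e^{-CN}\leq\tau\leq e^{-cN}$. We write $A\preceq A'$ if $|A|\leq N^CA'$ for large $N$, with $C$ independent of $N$ and of the point of $\cM$. Note that $\log\tau\preceq1$, and that $A\preceq\tau^\alpha$ with $\alpha>0$ implies $A\to0$.

By Lemma \ref{T}, the solutions of \eqref{match} near $(\sigma,p)$ form a smooth graph over $p$, along which
\begin{equation}\label{dtau}
\nabla_p\tau_i\preceq\tau.
\end{equation}

\subsection{Function spaces}
There will be necks at the $2N$ points $p_i$ and $\bar p_i$. We describe each construction near $p_i$ and extend it evenly. Let $\rho$ be the distance to the nearest of these points. Viewed on $\R^n$, it is the distance to a union of $2N$ spheres. Put $\rho_i=|x-p_i|$, and let $\Omega\subset\R^n$ be obtained by deleting the sets $\{\rho_i<\tau_i/2\}$ and their mirror images. Near $p_i$ we use the coordinates $(s,\theta)$ given by
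\[
x-p_i=\tfrac12\tau_ie^s\omega,\qquad\omega=(\cos\theta,\sin\theta),\qquad s\geq0.
\]
Fix a smooth cutoff $\chi$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Set $\chi_\delta=\chi(\rho/\delta)$.

For $\phi$ on $\Omega$, let $\|\phi\|_k$ be the supremum over $x\in\Omega$ of $(1+|x|)^{-1}$ times the scale invariant $C^{k,1/2}$ norm of $\phi$ on $\Omega\cap B_{\rho(x)/4}(x)$. Define Banach spaces $\cX$ and $\cY$ by the norms
\[
\|f\|_\cY=\|\rho^2f\|_0,\qquad\|\phi\|_\cX=\|\phi\|_2+\|L\phi\|_\cY,
\]
where elements of $\cX$ must satisfy $\partial_s\phi=0$ on $\partial\Omega$. At infinity these resemble the cone H\"older spaces of \cite{KKM}.

For $b\in\R^N$ set $U_b=w^{-1/2}\sum_jb_jB(\cdot,p_j)$, so that $LU_b=0$ where $\rho>0$.

\begin{lemma}\label{outer}
The following hold.
\begin{enumerate}
\item If $f\in\cY$ vanishes for $\rho<\delta$, then $\psi=L^{-1}f$ satisfies $\|\psi\|_2\preceq\|f\|_\cY$. For $\rho\leq\delta/2$ and each $k$, also $\nabla^k\psi\preceq\delta^{-k}\|f\|_\cY$.
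\item $\|U_b\|_2\preceq|b|$. On $\Omega\cap\{\rho_i\leq4\delta\}$,
\begin{equation}\label{expansion}
U_b=w_i^{-1/2}\big(b_i(s-1)+(Tb)_i\big)+e,\qquad\rho^k\nabla^ke\preceq|b|\rho\ \text{ for each }k.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\|f\|_\cY=1$, and fix a compact neighborhood $K'\subset P$ of $K$ and its mirror image. By Proposition \ref{green}(3), the part of $f$ in $K'$ contributes at most $CN(\log\delta)^2$ to $|\psi|$ on any fixed ball. The remaining part is bounded, so its contribution is locally bounded by the $L^2(\gamma)$ estimate and elliptic regularity. Schauder estimates and Proposition \ref{infinity} give (1), the last assertion because $L\psi=0$ for $\rho<\delta$. The bound on $\|U_b\|_2$ follows in the same way.

By Proposition \ref{green}(3) and the separation of the points, near $p_i$ we have
\[
\sqrt{w}\,U_b=b_i\log\rho_i+(\mathbf Bb)_i+b_i\log(2\sqrt{w_i})
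\]
up to an error $\preceq|b|\rho$. Since $s=\log\rho_i+\log(2\sqrt{w_i})-\log\sigma_i$, this is \eqref{expansion} for $k=0$. For the derivatives, apply interior estimates at scale $\rho$ to $\Delta_Pe=-\nabla\log w\cdot\nabla U_b-U_b/2$.
\end{proof}

Set $U=U_\sigma$. As $T\sigma=\sigma$, near $p_i$ we have
\begin{equation}\label{U}
\rho^k\nabla^k(U-\tau_is)\preceq\tau\rho.
\end{equation}

\subsection{The initial hypersurfaces}
The standard half-catenoid and its unit normal are
\[
\cC=(\cosh s\,\omega,\ s),\qquad\nu_\cC=(-\sech s\,\omega,\ \tanh s).
\]
We define maps into $P\times\R$, and hence equivariant maps $\Omega\to\R^{n+1}$, by
\[
X_0=\chi_\delta\,(p_i+\tau_i\cC)+(1-\chi_\delta)(x,U),\qquad\xi=\chi_\delta\,\nu_\cC+(1-\chi_\delta)e_z,\qquad X_\phi=X_0+\phi\,\xi.
\]
The horizontal part of $p_i+\tau_i\cC$ is $x+\tau_i^2\omega/(4\rho_i)$. Since $\tau\delta=\tau^3/\delta^2=\tau^{5/3}$, it follows from \eqref{U} that over $\{\rho\geq\delta/2\}$ the image of $X_0$ is the graph of a function $\hat u$ with
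\begin{equation}\label{uhat}
\rho^k\nabla^k(\hat u-U)\preceq\tau^{5/3},\qquad\hat u=U\ \text{ for }\rho\geq2\delta.
\end{equation}

Suppose $\|\phi\|_\cX\leq\tau^{3/2}$. Let $\nu$ be the unit normal of $X_\phi$ close to $\xi$, and let $h=\langle\mathbf H+X_\phi/2,\nu\rangle$. Write the Gaussian area element of $X_\phi$ as $jw\,dx$, and let $\cA(\phi)$ be its total mass. A variation with velocity $W$ that keeps the boundary in $\Pi$ satisfies
\begin{equation}\label{first}
\dot\cA=-\int h\,\langle W,\nu\rangle\,jw\,dx.
\end{equation}
There is no boundary term, because $\partial_s\phi=0$ makes $X_\phi$ meet $\Pi$ orthogonally. We normalize the self-shrinker equation as
\begin{equation}
\cH(\phi)=\Big(\chi_\delta\,j\langle\xi,\nu\rangle+\frac{1-\chi_\delta}{\langle\xi,\nu\rangle}\Big)h.
\end{equation}
For $\rho\geq2\delta$ and $u=U+\phi$ this reads
\begin{equation}\label{graph}
\cH(\phi)=Lu-\frac{\nabla^2u(\nabla u,\nabla u)}{1+|\nabla u|^2}.
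\end{equation}
Thus $\cH$ is a smooth map into $\cY$. We compare its derivative with the operator
\[
\cL=L+2\chi_\delta\,\rho^{-2}\sech^2s,
\]
which is symmetric on $\cX$ with respect to $\gamma$. Let $J=\partial_s^2+\partial_\theta^2+2\sech^2s$. In the coordinates $(s,\theta)$,
\begin{equation}\label{LJ}
\rho^2\cL-J\ \text{ has coefficients of size } O(\tau^{2/3})\ \text{ for }\rho\leq4\delta.
\end{equation}

\begin{lemma}\label{errors}
We have $\|\cH(0)\|_\cY\preceq\tau^{5/3}$. If $\|\phi\|_\cX\leq\tau^{3/2}$, then $\|D\cH(\phi)-\cL\|_{\cX\to\cY}\preceq\tau^{1/3}$.
\end{lemma}

\begin{proof}
For $\rho\leq\delta$ the profile of $X_0$ is minimal in $P\times\R$. So $h$ is minus the normal derivative of $\log(we^{-z^2/4})$, which is $\preceq\tau/\rho$. This gives $\rho^2\cH(0)\preceq\tau\delta$. For $\rho\geq\delta$ apply the graph equation \eqref{graph} to $\hat u$. By \eqref{uhat} the linear term is $\preceq\tau^{5/3}$ in $\cY$, and the cubic term is $\preceq\tau^3/\delta^2$. Derivatives obey the same scaled bounds.

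For $\rho\geq2\delta$, the derivative of the cubic term has norm $\preceq(\tau/\delta)^2$. Near a point with $\rho\leq3\delta$, dilate by $1/\rho$. Then $X_\phi$ and $\xi$ differ from a piece of catenoid of bounded geometry and its unit normal by $\preceq\tau^{1/3}$ in $C^{2,1/2}$. Indeed $\phi/\rho=O(\tau^{1/2})$, and $\nu_\cC-e_z=O(\tau/\delta)$ where $\chi_\delta\neq1$. After the dilation the logarithm of the weight has derivatives $O(\rho)$. For the exact catenoid and a constant weight, the linearization of $jh$ is $\rho^{-2}J$. Since $j=1+O(\tau^{2/3})$ for the exact catenoid where $\chi_\delta\neq1$, the claim follows from \eqref{LJ}.
\end{proof}

\begin{lemma}[Gaussian area]\label{area}
$\cA(0)-1+\pi|\sigma|^2\preceq\tau^{8/3}$.
\end{lemma}

\begin{proof}
In this proof we suppress errors that are $\preceq\tau^{8/3}$. Note that $\tau^2\delta=\tau^4/\delta^2=\tau^{8/3}$. Let $D=\{\rho>\delta\}$. Expanding $e^{-\hat u^2/4}\sqrt{1+|\nabla\hat u|^2}$, and using \eqref{uhat}, $LU=0$ and \eqref{U}, we find that the area over $D$ is
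\[
\gamma(D)+\frac12\int_D\Big(|\nabla U|^2-\frac{U^2}2\Big)d\gamma=\gamma(D)-2\sum_{i=1}^N\pi w_i\tau_i^2\log\frac{2\delta}{\tau_i}.
\]
The factor $2$ accounts for the mirror images.

The Euclidean area of the half-catenoid over $\{\rho_i\leq\delta\}$ exceeds that of the disk by $\pi\tau_i^2(\log(2\delta/\tau_i)-\frac12)$. The difference of the two area measures, projected to $P$, has total variation $\preceq\tau^2$. Also $z^2\preceq\tau^2$ there. So the excess of Gaussian area is $w_i$ times the Euclidean excess. Summing over the $2N$ necks, the logarithms cancel and $-\pi\sum w_i\tau_i^2=-\pi|\sigma|^2$ remains.
\end{proof}

\section{The linearized equation}\label{linear}

Fix a non-zero smooth function $\zeta\geq0$ with compact support in $(0,1)$. Near $p_i$ define the $\R^2$-valued function $Z_i=(w_i/w)\rho^{-2}\zeta(s)\,\omega$, and extend it evenly. Let $\cX_0\subset\cX$ consist of the functions orthogonal in $L^2(\gamma)$ to all $Z_i$. Equivalently, at each neck
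\begin{equation}\label{orth}
\int\phi\,\zeta(s)\,\omega\,ds\,d\theta=0.
\end{equation}

\begin{prop}\label{inverse}
The map $(\phi,\lambda)\mapsto\cL\phi-\sum\lambda_i\cdot Z_i$ is an isomorphism from $\cX_0\times(\R^2)^N$ onto $\cY$. Its inverse has norm $\preceq1$.
\end{prop}

\begin{proof}
Let $\|f\|_\cY=1$. We first construct an approximate solution, depending linearly on $f$.

\medskip\noindent\emph{Step 1: The necks.}
On the half-cylinder $s\geq0$ we solve
\[
J\phi_i=\rho^2\chi_\delta f+\lambda_i\cdot\zeta\omega,\qquad\partial_s\phi_i|_{s=0}=0,
\]
subject to \eqref{orth}. The right side is supported in $s\leq S=\log(4\delta/\tau_i)$. For the part independent of $\theta$, solve the ODE with zero initial data. The homogeneous solutions are $\tanh s$ and $s\tanh s-1$, so the result is $O(S^2)$ for $s\leq S+1$. On Neumann functions with zero mean in $\theta$, the operator $J$ is Fredholm between the unweighted H\"older spaces. Its kernel and cokernel are spanned by the components of $\sech s\,\omega$. We choose $\lambda_i$ to remove the cokernel, and add a kernel element to achieve \eqref{orth}. Thus $\lambda_i\preceq1$, and $\phi_i\preceq1$ in $C^{2,1/2}$ for $s\leq S+1$.

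Put $\phi'=\chi(\rho/2\delta)\phi_i$ near each $p_i$. By \eqref{LJ},
\[
\cL\phi'-\sum\lambda_i\cdot Z_i=f-f'
\]
up to an error $\preceq\tau^{2/3}$ in $\cY$. Here $f'$ consists of $(1-\chi_\delta)f$ and the terms in which the cutoff is differentiated. So $f'$ vanishes for $\rho<\delta$, and $\|f'\|_\cY\preceq1$.

\medskip\noindent\emph{Step 2: The sheet.}
Let $\psi=L^{-1}f'$. By Lemma \ref{T} we may choose $b\preceq1$ with $(Tb)_i=-\sqrt{w_i}\,\psi(p_i)$. Let
\[
\psi_i=w_i^{-1/2}b_i(s\tanh s-1),\qquad\delta'=\tau^{5/6}.
\]
Then $J\psi_i=0$, and $\psi_i$ satisfies \eqref{orth} and the Neumann condition. On $\delta'\leq\rho_i\leq2\delta'$, Lemma \ref{outer} gives
\[
\psi+U_b-\psi_i\preceq\delta'/\delta+\delta'+(\tau/\delta')^2\preceq\tau^{1/6}
\]
in the scale invariant $C^{2,1/2}$ norm. Set
\[
\phi''=\chi(\rho/\delta')\psi_i+(1-\chi(\rho/\delta'))(\psi+U_b).
\]
For $\rho\geq2\delta'$ we have $L\phi''=f'$ and $\sech^2s=O(\tau^{1/3})$. For $\rho\leq2\delta'$ we have $f'=0$ and may use \eqref{LJ}. Hence $\|\cL\phi''-f'\|_\cY\preceq\tau^{1/6}$.

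The map $f\mapsto(\phi'+\phi'',\lambda)$ thus has norm $\preceq1$ and is a right inverse up to an error $\preceq\tau^{1/6}$. A Neumann series gives an exact right inverse of norm $\preceq1$.

\medskip\noindent\emph{Step 3: Injectivity.}
Suppose $\phi\in\cX_0$ and $\cL\phi=\sum\lambda_i\cdot Z_i$. Write any $f\in\cY$ as $\cL\tilde\phi-\sum\tilde\lambda_i\cdot Z_i$ with $\tilde\phi\in\cX_0$. Then
\[
\int\phi f\,d\gamma=\int\phi\,\cL\tilde\phi\,d\gamma=\int\tilde\phi\,\cL\phi\,d\gamma=0.
\]
So $\phi=0$ and $\lambda=0$.
\end{proof}

\section{Existence of $\Sigma_N$}\label{existence}

By Lemma \ref{errors}, Proposition \ref{inverse} and the contraction mapping principle, for each $(a,p)\in\cM$ there is a unique $\phi\in\cX_0$ with $\|\phi\|_\cX\leq\tau^{3/2}$ such that
\begin{equation}\label{projected}
\cH(\phi)=\sum\lambda_i\cdot Z_i
\end{equation}
for some $\lambda$. Moreover $\|\phi\|_\cX\preceq\tau^{5/3}$.

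This solution depends smoothly on $p$ along the local solution manifold of \eqref{match}. To see this, identify nearby domains $\Omega$ by diffeomorphisms which preserve $(s,\theta)$ near the necks and are the identity away from them. These preserve $\cX_0$. The implicit function theorem then applies to \eqref{projected}, and uniqueness identifies its solutions with the ones above. In particular $\cA(\phi)$ is continuous on $\cM$.

\begin{prop}\label{critical}
If $(a,p)$ maximizes $\cA(\phi)$ over $\cM$, then $\cH(\phi)=0$. Furthermore
\begin{equation}\label{value}
\cA(\phi)=1-\pi e^{-2m_N}(1+o(1)).
\end{equation}
\end{prop}

\begin{proof}
At any point of $\cM$, Lemma \ref{errors} gives $\|\cH(t\phi)\|_\cY\preceq\tau^{5/3}$ for $0\leq t\leq1$. By \eqref{first},
\[
\cA(\phi)-\cA(0)\preceq\tau^{10/3}\int_\Omega(1+|x|)^2\rho^{-2}d\gamma\preceq\tau^{10/3}.
\]
Since $|\sigma|^2=e^{-2\Phi}\geq\tau^2$, Lemma \ref{area} yields
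\[
\cA(\phi)=1-\pi e^{-2\Phi(a,p)}\big(1+O(\tau^{1/2})\big).
\]
Compare a maximizer $(a,p)$ of $\cA(\phi)$ with a maximizer of $\Phi$. We obtain $\Phi(a,p)\geq m_N-C\tau^{1/2}>m_N-1/N$, and \eqref{value} follows. As $w_i\geq2\varepsilon$ and $p_i\neq\bar p_i$, all nearby solutions of \eqref{match} also belong to $\cM$. Therefore $\dot\cA=0$ for every velocity $\dot p\in(\R^2)^N$.

We evaluate $\dot\cA$ by \eqref{first}. By \eqref{projected}, $h$ vanishes outside the regions $0\leq s\leq1$. There
\[
W=\dot p_i+\dot\tau_i\cC+\dot\phi\,\nu_\cC,\qquad\nu=\nu_\cC+O(\tau^{1/2}),\qquad hj=\frac{\cH(\phi)}{\langle\nu_\cC,\nu\rangle}.
\]
The term $\dot\phi\,\nu_\cC$ contributes nothing, because $\dot\phi$ satisfies \eqref{orth}. With $c_*=\pi\int\zeta\sech s\,ds>0$ we get
\[
0=\dot\cA=2\sum_iw_i\Big(c_*\lambda_i\cdot\dot p_i+O\big(|\lambda_i|(\tau^{1/2}|\dot p_i|+|\dot\tau_i|)\big)\Big).
\]
Taking $\dot p=\lambda$ and using \eqref{dtau}, we conclude that $\lambda=0$.
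\end{proof}

Fix such a maximizer. We define $\Sigma_N$ as the union of $X_\phi(\Omega)$ and its reflection in $\Pi$. Since $\partial_s\phi=0$ at $s=0$, the even extension of $\phi$ in $s$ is $C^{2,1/2}$. So $\Sigma_N$ is an immersed self-shrinker, smooth by elliptic regularity.

\section{Ends of $\Sigma_N$}\label{ends}

It remains to show that the two sheets do not meet, even at infinity.

\begin{lemma}\label{positive}
On $D=\{\rho>\delta\}$ we have $U\geq c\tau(1+|x|)$.
\end{lemma}

\begin{proof}
By \eqref{U}, $U>\tau$ on $\partial D$. Consider the function $\max(U,0)$ on $\R^n$, which vanishes near the poles of $U$, and the function $\min(U,0)\mathbf 1_D$. Both lie in $H^1(\gamma)$, and $Q$ vanishes on their span because $LU=0$ and they are non-zero on disjoint sets. If the second were non-zero, this span would be two-dimensional, contradicting \eqref{indexone}. Hence $U\geq0$ on $D$.

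It follows that $\operatorname{div}(w\nabla U)\leq0$ on $D$. Testing with $f=\max(\tau-U,0)\mathbf 1_D$ gives $\int|\nabla f|^2d\gamma\leq0$, so $U\geq\tau$ on $D$. Finally $L|x|=(n-1)/|x|>0$. For a large fixed $R$, the maximum principle gives $U\geq\tau|x|/R$ on $\{|x|>R\}$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{main}.}
For $\rho\geq2\delta$ the upper half of $\Sigma_N$ is the graph of $u=U+\phi$. Lemmas \ref{outer} and \ref{positive} and the bound $\|\phi\|_\cX\leq\tau^{3/2}$ give
\begin{equation}\label{ubound}
c\tau(1+|x|)\leq u\preceq\tau(1+|x|).
\end{equation}
For $\rho\leq3\delta$ the upper half is a small scale invariant $C^1$ perturbation of a half-catenoid, and so is embedded. Its height is $\tau_is+\phi\tanh s$ for $\rho\leq\delta$, and is at least $\tau$ for $\delta\leq\rho\leq3\delta$. Thus the height is positive away from the boundary. So $\Sigma_N$ is properly embedded and is the double of the connected manifold $\Omega$. This gives (b) and (c).

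Outside the necks the slope of $\Sigma_N$ tends to zero uniformly and its height tends to zero locally uniformly. The necks have total area $\preceq\delta^2$. This gives (d). Since $\lambda(\Sigma_N)=2\cA(\phi)$, item (a) follows from \eqref{value} and Proposition \ref{config}.

For $t<0$ close to $0$, the function $\sqrt{-t}\,u(x/\sqrt{-t})$ solves graphical MCF on $\{\frac12<|x|<4\}$, with $C^{2,1/2}$ norm bounded independently of $t$. By interior estimates all its derivatives are bounded up to $t=0$ on smaller annuli. It therefore converges smoothly as $t\to0^-$ to a function $u_\infty$ that is homogeneous of degree one. Now \eqref{ubound} gives (e). \qed

\section{Fattening}\label{fattening}

In this section we prove Theorem \ref{main2}. Set $\eta=1/(8n^2)$, and take $N$ so large that $u_\infty<\eta|x|$ for $x\neq0$. Choose $\kappa\in(0,\eta)$ with $u_\infty>\kappa|x|$ for $x\neq0$.

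\begin{prop}\label{fat}
Let $\{M_t\}_{-1\leq t<0}$ be a smooth, properly embedded MCF. Suppose $M_t/\sqrt{-t}\to\Sigma_N$ smoothly on compact sets, with multiplicity one, as $t\to0^-$. Then for all small $t>0$ the level set flow starting from $M_{-1}$ at time $-1$ contains the set
\begin{equation}\label{fatset}
\{(x,z):|x|^2\leq t,\ |z|\leq\kappa|x|\}.
\end{equation}
\end{prop}

We recall some facts on the level set flow (\cite{ES}, \cite{Il}, \cite{HW}). Let $\cK^\pm$ be the space-time tracks of the level set flows of the two closed regions bounded by $M_{-1}$. The level set flow of $M_{-1}$ is $\cK^+\cap\cK^-$. Each $\cK^\pm$ is the largest weak set flow with its initial data. A closed subset of space-time is a weak set flow exactly when no \emph{strong barrier} that is initially disjoint from it ever touches it \cite{HW}. Here a strong barrier is a smooth family of compact regions whose boundaries move inward strictly faster than MCF.

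\begin{lemma}\label{barrier}
Let $\cK$ be $\cK^+$ or $\cK^-$, and let $Z\subset\R^{n+1}\times[0,t_0]$ be compact with $Z(0)\subset\cK(0)$. Suppose that each point of $Z\setminus\cK$ satisfies one of the following in $\R^{n+1}\times[0,t_0]$:
\begin{enumerate}[(i)]
\item It is an interior point of $Z$.
\item Near it, $Z$ contains a static hyperplane through the point.
\item Near it, $Z$ contains $\{g\leq0\}$ for a smooth function $g$. At the point, $g=0$, $Dg\neq0$ and $g_t\geq\Delta g-D^2g(\nu,\nu)$, where $\nu=Dg/|Dg|$.
\end{enumerate}
Then $Z\subset\cK$.
\end{lemma}

\begin{proof}
A strong barrier cannot first touch $Z\cup\cK$ at a point of $\cK$, or at an interior point of $Z$. In cases (ii) and (iii), comparing velocities and curvatures at a first contact contradicts the strict inequality for the barrier. So $Z\cup\cK$ is a weak set flow, and it lies in $\cK$ by maximality.
\end{proof}

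\noindent\emph{Proof of Proposition \ref{fat}.}
Consider the closed cones
\[
\Gamma^+=\{|z|\leq\kappa|x|\},\qquad\Gamma^-=\{|z|\geq\eta|x|\}.
\]
The complement of $\Sigma_N$ has two components: the region $O^+$ between the sheets, and the region $O^-$ containing the holes. By Theorem \ref{main}(e) there is $R\geq4$ such that the closed ball of radius $2\sqrt n$ about any $Y\in\Gamma^\pm$ with $|Y|=R$ lies in $O^\pm$.

Label $\cK^\pm$ so that, for $t$ near $0$, compact subsets of $O^\pm$ lie on the corresponding side of $M_t/\sqrt{-t}$. A ball of radius $2\sqrt{-nt}$ at time $t<0$ survives under MCF until time $-t$. So there is $r_0>0$ such that
\begin{equation}\label{persist}
Y\in\cK^\pm(t)\quad\text{whenever }Y\in\Gamma^\pm,\ |Y|\leq r_0,\ 0\leq t\leq|Y|^2/R^2.
\end{equation}
The case $Y=0$ follows since $\cK^\pm$ is closed. Put $t_0=r_0^2/R^2$.

\medskip\noindent\emph{The sheets can separate.}
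Each point of $\Gamma^+$ lies on a hyperplane contained in $\Gamma^+$. By \eqref{persist} and Lemma \ref{barrier}(ii),
\begin{equation}\label{plus}
\Gamma^+\cap\overline B_{r_0}\subset\cK^+(t)\quad\text{for }0\leq t\leq t_0.
\end{equation}

\medskip\noindent\emph{A hole can open.}
For $0\leq t\leq t_0$ let
\[
Z_1=\big\{|z|\geq\eta\sqrt{|x|^2+2nt}\big\},\qquad Z_2=\big\{|x|^2\leq t+2nz^2,\ |z|\leq\sqrt t/(2n)\big\}.
\]
The function $g=\eta\sqrt{|x|^2+2nt}\mp z$ is convex in space and satisfies $g_t\geq\Delta g$. So (iii) holds on the boundary of $Z_1$ for $t>0$.

For $g=|x|^2-2nz^2-t$ we have $g_t=-1$. If $\nu'$ denotes the horizontal part of $\nu$, then
\[
\Delta g-D^2g(\nu,\nu)=2n-2(1+2n)|\nu'|^2,\qquad|\nu'|^2=\frac{|x|^2}{|x|^2+4n^2z^2}.
\]
On $Z_2\cap\{g=0\}$ we have $4n^2z^2\leq t\leq|x|^2$. Hence $|\nu'|^2\geq\frac12$ and $\Delta g-D^2g(\nu,\nu)\leq-1$. So (iii) holds there when $|z|<\sqrt t/(2n)$. The points of $Z_2$ with $|z|=\sqrt t/(2n)$ and $t>0$ are interior to $Z_1$, because $|x|^2\leq2t$ and $\eta\sqrt{2n+2}<1/(2n)$.

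Finally $Z_2\subset B_{r_0/2}$ and $Z_1\subset\Gamma^-$. By \eqref{persist}, the set $Z=(Z_1\cup Z_2)\cap\overline B_{r_0}$ lies in $\cK^-$ at time $0$ and along $\partial B_{r_0}$. Lemma \ref{barrier} gives $Z_2\subset\cK^-$. The set \eqref{fatset} lies in $Z_2(t)$, so together with \eqref{plus} this proves the proposition. \qed

\medskip\noindent\emph{Proof of Theorem \ref{main2}.}
Lee-Zhao (Theorem 1.1 in \cite{LZ}) proved that, in any dimension, every asymptotically conical self-shrinker $\Sigma$ is the model of a Type I singularity of an MCF of closed embedded hypersurfaces. After a translation and rescaling, this flow is smooth for $-1\leq t<0$, and $M_t/\sqrt{-t}\to\Sigma$ smoothly on compact sets with multiplicity one. By Chodosh-Schulze \cite{CS}, the limit at time $0$ has an isolated conical singularity at the origin.

Apply this to $\Sigma=\Sigma_N$. The set \eqref{fatset} has non-empty interior, so Proposition \ref{fat} gives the first assertion. The second follows by taking $M_t=\sqrt{-t}\,\Sigma_N$. \qed

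\section{The stability operator of $\Pi$}\label{appendix}

\noindent\emph{Proof of Proposition \ref{green}.}
Let $k_t(x,y)\geq0$ be the kernel with respect to $\gamma$ of the semigroup generated by $L-\frac12$ on invariant functions. The non-zero eigenvalues of $\frac12-L$ are at least $1$, so
\[
G=2-\int_0^\infty e^{t/2}(k_t-1)\,dt.
\]
For $t\geq1$ the eigenfunction expansion gives
\[
|k_t(x,y)-1|\leq e^{1-t}\sqrt{k_1(x,x)k_1(y,y)}.
\]
The value $k_1(x,x)$ is at most that of the full Mehler kernel, which is $C\exp\big(\frac{|x|^2}{2(1+\sqrt e)}\big)\leq Ce^{|x|^2/5}$. Using $k_t\geq0$ for $t\leq1$, we obtain $G\leq Ce^{(|x|^2+|y|^2)/10}$. Since $\sqrt w\,e^{|x|^2/10}\leq Cw^{1/12}$, this proves (1). Item (2) restates $L^{-1}1=2$, and (4) follows from \eqref{indexone}.

For (3), note that $\sqrt w\,L(w^{-1/2}\,\cdot\,)=\Delta_P+V$ with $V$ smooth on $P$, and that
\[
(\Delta_P+V)B(\cdot,y)=2\pi(\delta_y+\delta_{\bar y}).
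\]
Subtract from $B(\cdot,y)$ the two logarithms, cut off inside $P$, and divide by $\sqrt w$. The result is $L^{-1}$ of a compactly supported function which is bounded in every $L^q$, $q<\infty$, locally uniformly in $y$. It is therefore locally bounded in $C^1(\R^n)$. This gives the bound on $G$ and, by symmetry, the Lipschitz property of $E$. Smoothness of $E(x,x)$ is the usual local regularity of the Robin function of a Schr\"odinger operator on a surface (see the appendix of \cite{CSt}). \qed

\medskip\noindent\emph{Proof of Proposition \ref{infinity}.}
For $|x|\geq R$ with $R$ large,
\[
L\Big(|x|-\frac n{|x|}\Big)=-\frac1{|x|}+\frac{n(n-3)}{|x|^3}\leq-\frac1{2|x|}.
\]
The maximum principle gives $|\psi|\leq C|x|$. Set $v(x,t)=\sqrt{-t}\,\psi(x/\sqrt{-t})$ for $\frac12<|x|<4$ and $-(2R)^{-2}<t<0$. Then $v$ is bounded, and
\[
v_t-\Delta v=-(-t)^{-1/2}(L\psi)(x/\sqrt{-t}).
\]
The right side is bounded in $C^{0,1/2}$ in the space variable, uniformly in $t$. The interior Schauder estimate of Brandt \cite{Br} needs no regularity in time, and bounds $v(\cdot,t)$ in $C^{2,1/2}(\{1\leq|x|\leq2\})$ for $t\geq-(4R)^{-2}$. This is the claim for $\ell\geq4R$. The remaining range follows from elliptic Schauder estimates. \qed

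\end{document}
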